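\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsthm}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand\card[1]{\left| {#1} \right|}
\newcommand\Prob[2]{{\Pr_{#1}\left[ {#2} \right]}}
\newcommand\Expect[2]{{\mathop{\mathbb{E}}_{#1}\left[ {#2} \right]}}
\newcommand\eps{\varepsilon}
\newcommand\F{\mathbb{F}}
\newcommand\val{{\sf val}}
\newcommand\Tr{{\sf Tr}}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}

\title{Parallel Repetition for Three Players: No Uniform Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Raz's theorem bounds the value of a repeated $2$-player game in terms of the value of the base game and the length of its answers. We show that for $3$ players there is no such theorem, with any rate of decay. For every $n$ we construct a $3$-player {\sf XOR} game, with one-bit answers, whose value is at most $0.96$ and whose $n$-fold repetition has value at least $0.49$. For $4$ players we give an explicit {\sf XOR} game that has value $1-\Omega(1)$ and retains value $0.49$ for a number of repetitions exponential in the length of its questions.
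\end{abstract}

\section{Introduction}
\subsection{Multi-player Parallel Repetition and the Size of the Game}
In a $k$-player game $G$, a verifier draws a tuple of questions from a known distribution and hands one question to each player. The players answer without communicating, and the verifier applies a predicate to the questions and answers. The value $\val(G)$ is the best winning probability. In $G^{\otimes n}$ the verifier draws $n$ independent tuples, each player sees all of their $n$ questions at once, and the players must win every copy. We call $G$ an {\sf XOR} game if each answer is one bit and the players win when the sum of their answers modulo $2$ equals a function of the questions, called the \emph{target}. The {\sf GHZ} game is the basic $3$-player example.

Parallel repetition was proposed in~\cite{FRS} as a way to reduce the error of multi-prover proofs. For $2$ players it does so: by Raz's theorem~\cite{Raz}, in the form due to Holenstein~\cite{Holenstein}, a game with value at most $1-\eps$ and $s$-bit answers satisfies
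\begin{equation}\label{eq:raz}
\val(G^{\otimes n})\leq 2^{-\Omega(\eps^3 n/s)}.
\end{equation}
The number of questions does not appear in~\eqref{eq:raz}. This is what makes the theorem useful for interactive proofs and PCPs, where the game grows with the input and a constant number of repetitions has to suffice.

Whether Raz's theorem extends to more players is a long-standing question. Verbitsky~\cite{Verbitsky} proved that $\val(G^{\otimes n})$ tends to $0$ for each fixed game of value less than $1$. Dinur, Harsha, Venkat and Yuen~\cite{DHVY} proved exponential decay for connected games, a class containing all games whose question distribution has full support. Their exponent involves a spectral gap that may shrink as the game grows, and they raised the possibility that it could be made independent of the size of the game, as in~\eqref{eq:raz}. For the {\sf GHZ} game, polynomial decay was shown in~\cite{HR,GHMRZ} and exponential decay by Braverman, Khot and Minzer~\cite{BKM}. Further classes of games were treated in~\cite{BBKLM,BBKLMM,LLM}, and recently Braverman and Minzer~\cite{BM} proved that every $k$-player {\sf XOR} game of value less than $1$ has $\val(G^{\otimes n})\leq 2^{-c(G)n}$ for some $c(G)>0$. These results leave open whether the exponent can be bounded below in terms of $\eps$, $s$ and $k$ alone.

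The negative results closest to ours concern other parameters or other models. Feige and Verbitsky~\cite{FV} showed that~\eqref{eq:raz} must depend on $s$, and H\k{a}z{\l}a, Holenstein and Rao~\cite{HHR} gave slowly decaying multi-player games, again with long answers. Holmgren and Yang~\cite{HY} showed that repetition can fail for three \emph{non-signaling} players.

\subsection{Our Results}
We show that Raz's theorem does not extend to three players, even with one-bit answers, and even if one asks only for the value to drop below $0.49$.
\begin{thm}\label{thm:three}
For every sufficiently large integer $D$ there is a $3$-player {\sf XOR} game $G_D$, with questions of $D^{O(D)}$ bits, such that
\[
\val(G_D)\leq 0.96
\qquad\text{and}\qquad
\val(G_D^{\otimes n})\geq \frac12-\frac{n^2}{D}\quad\text{for all } n.
\]
\end{thm}
By~\eqref{eq:raz}, three is the smallest number of players for which this can happen. With one more player the failure is far larger, and the game is explicit.
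\begin{thm}\label{thm:four}
There is $\eps>0$ such that for every prime $r\geq 5$ there is a $4$-player {\sf XOR} game $H_r$, with questions of $2r$ bits, such that
\[
\val(H_r)\leq 1-\eps
\qquad\text{and}\qquad
\val(H_r^{\otimes n})\geq \frac12-\frac{rn^2}{2^{r}}\quad\text{for all } n.
\]
\end{thm}
The verifier of $H_r$ performs ${\sf poly}(r)$ operations in $\F_{2^r}$. Thus there are efficient $4$-prover verifiers with error bounded away from $1$ for which no polynomial number of parallel repetitions brings the error below $0.49$. In both theorems the proof gives more: if one player may send a \emph{single bit} to another, then all $n$ copies are won with probability $1-o(1)$, for $n=o(\sqrt{D})$ and $n=o(\sqrt{2^r/r})$ respectively.

We record two consequences. The first shows that the exponents in~\cite{BM} and~\cite{DHVY} must depend on the game, which rules out the possibility raised in~\cite{DHVY}. The second shows that repetition may have essentially no effect.
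\begin{corollary}\label{cor:main}
Let $\gamma>0$.
\begin{enumerate}
\item For each $k\geq 3$ there is a $k$-player {\sf XOR} game $G$, whose question distribution has full support, such that $\val(G)\leq 0.97$ and $\val(G^{\otimes n})\geq \frac14\cdot 2^{-\gamma n}$ for all $n$.
\item There is $s=s(\gamma)$ such that for every $n$, some $3$-player game $G$ with $s$-bit answers has $0.49\leq \val(G)\leq 0.96$ and $\val(G^{\otimes n})\geq \val(G)-\gamma$.
\end{enumerate}
\end{corollary}
Our games grow with $n$, so nothing here conflicts with exponential decay for each fixed game. We also do not know whether three players can withstand as many repetitions as four: for $m$-bit questions, Theorem~\ref{thm:three} gives $(\log m)^{1/2-o(1)}$ repetitions, whereas Theorem~\ref{thm:four} gives $2^{\Omega(m)}$.

\subsection{Proof Idea}
Say that the players \emph{share} a bit if each of them can compute a bit from their own questions so that these bits sum to it. In both of our games the target is a product $f\cdot g$, where one player knows $f$ and another knows $g$. In a single copy this product is hard to share. We arrange that it is easy to share $f_i\cdot g_j$ when the two factors come from \emph{different} copies $i\neq j$. This is enough to defeat repetition.
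\begin{lemma}\label{lem:cross}
Let $G$ be an {\sf XOR} game with target $f\cdot g$, where the bit $f$ is determined by the first player's question. Write $f_i,g_i$ for the values of $f,g$ in copy $i$. Suppose that $G^{\otimes n}$ has a strategy under which, with probability at least $1-\delta$, for every $i$ the answers in copy $i$ sum to $\sum_{j\neq i}f_ig_j$. Then $\val(G^{\otimes n})\geq (1-\delta)/2$.
\end{lemma}
\begin{proof}
Let $\kappa=g_1+\ldots+g_n\in\F_2$, so that $\sum_{j\neq i}f_ig_j=f_ig_i+\kappa f_i$. For $b\in\F_2$, modify the strategy by having the first player add $bf_i$ to their $i$th answer, for each $i$. If the event in the statement occurs and $\kappa=b$, then every copy is won. For one of the two values of $b$ this has probability at least $(1-\delta)/2$.
\end{proof}
If the player who knows $g$ sends $\kappa$ to the first player, then the success probability is $1-\delta$. This is the one-bit protocol mentioned above. Betting on one parity in order to win several copies goes back to Feige~\cite{Feige} (see also~\cite{FV}). The correction by $\kappa f_i$ is Beaver's multiplication trick~\cite{Beaver}, with the other copies supplying the mask.

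To tell ``the same copy'' from ``a different copy'', we give each copy a public random label. We then need a family of games in which $f_ig_j$ can be shared when the labels differ, but not when they are equal.

\paragraph{Four Players.}
We start from {\sf GHZ} questions $\alpha,\beta,\alpha+\beta$ over a large field of characteristic $2$, and add a player who holds $\alpha+\lambda\beta$. The label is $\lambda$, the cross-ratio of the four linear forms. If two copies have non-conjugate labels, then a short identity shares any $\F_2$-bilinear form across them. Within one copy there is a parity obstruction.

\paragraph{Three Players.}
Three linear forms have no cross-ratio, so we use noise in place of the fourth player. Each label $\ell$ comes with a random function $u_\ell$ on the edges of a dense graph of high girth. The players receive {\sf GHZ} questions $x,y,x+y$ and partial views of an edge $e$, and the target is $x_0\cdot u_\ell(e)$. They also receive a long table of hints, with one entry for each edge $e'$ and each label $m\neq\ell$. Reading that entry lets them share $x_0\cdot u_m(e')$, which is what Lemma~\ref{lem:cross} needs.

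Each entry is corrupted with probability $1/D$, so a strategy can usefully combine only about $D$ entries. We make this precise by Fourier decoding in the style of H\aa stad~\cite{Hastad}, on a quotient of the noisy cube as in Khot and Naor~\cite{KN}. A good strategy for one copy then expresses $u_\ell$, on most edges, in terms of a few entries belonging to the other labels. We show that such an expression can be described by ${\sf poly}(D)$ bits per \emph{vertex}, while $u_\ell$ has one random bit per \emph{edge}. When the degree is large this is impossible.

\section{Proof of Theorem~\ref{thm:three}}
\subsection{The Game}
Throughout this section $D$ is a sufficiently large integer, $d=D^3$ and $N=2d^{2D}$. The graph we need comes from the usual greedy argument (cf.~\cite{ES}).
\begin{lemma}\label{lem:graph}
There is a bipartite graph $(P\cup Q,E)$ with $\card{P}=\card{Q}=N$ and $Nd/2\leq\card{E}\leq Nd$ that has no cycle of length at most $2D$.
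\end{lemma}
\begin{proof}
Take a maximal set $E$ of edges between $P$ and $Q$ with all degrees at most $d$ and no cycle of length at most $2D$. If every vertex of $P$ has degree $d$, we are done. Otherwise let $p\in P$ have smaller degree. By maximality, every $q\in Q$ of degree less than $d$ is within distance $2D-1$ of $p$. There are at most $d^{2D}=N/2$ such vertices, so at least $N/2$ vertices of $Q$ have degree $d$.
\end{proof}
Fix this graph and let $V=P\cup Q$. When we write $e=pq$, we always mean $p\in P$ and $q\in Q$. Let $u_1,\ldots,u_D\colon E\to\F_2$ be functions, to be chosen in Lemma~\ref{lem:count}. Let $U=\F_2\times\F_2^{[D]\times V}$, and denote the coordinates of $x\in U$ by $x_0$ and $x_{m,v}$. For $\ell\in[D]$ put $\Omega_\ell=([D]\setminus\{\ell\})\times E$, and define a linear map $M_\ell\colon U\to\F_2^{\Omega_\ell}$ by
\[
(M_\ell x)_{m,e}=u_m(e)\,x_0+x_{m,p}+x_{m,q}\qquad\text{for } m\neq \ell \text{ and } e=pq\in E.
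\]
\begin{definition}\label{def:game}
In the game $G_D$, the verifier picks $\ell\in[D]$ uniformly and sends it to all three players. It then samples the following independently: a uniform edge $e=pq$, a fair coin, uniform $x,y\in U$, a uniform $w\in\F_2^{\Omega_\ell}$, and a vector $\sigma\in\F_2^{\Omega_\ell}$ whose coordinates are independently $1$ with probability $1/D$.
\begin{itemize}
\item Alice gets $w$ and $x$. She also gets $p$ if the coin is heads, and $e$ if it is tails.
\item Bob gets $w$ and $y$. He also gets $e$ if the coin is heads, and $q$ if it is tails.
\item Charlie gets $e$, $z=x+y$ and $h=w+M_\ell x+\sigma$. He does not see the coin.
\end{itemize}
Each player answers with one bit, and they win if the answers sum to $x_0\cdot u_\ell(e)$.
\end{definition}
The questions have $O(DNd)=D^{O(D)}$ bits. Observe that Alice always knows $p$, Bob always knows $q$, and exactly one of the two is given $e$.

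\subsection{From Distinct Labels to Winning All Copies}
\begin{lemma}\label{lem:repeated}
For any $u_1,\ldots,u_D$ and any $n$, we have $\val(G_D^{\otimes n})\geq \frac12-\frac{n^2}{D}$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:cross} with $f=x_0$ and $g=u_\ell(e)$. Suppose that the $n$ labels are distinct; if not, the players answer arbitrarily. Fix $i\neq j$. Let $w,x,y,z,h,\sigma$ be the vectors of copy $i$, and let $m$ and $e=pq$ be the label and the edge of copy $j$. As $m$ differs from the label of copy $i$, the pair $(m,e)$ is a coordinate of $w$ and $h$.

Alice computes $x_{m,p}$, Bob computes $y_{m,q}$, and Charlie computes $h_{m,e}+z_{m,q}$. Whichever of Alice and Bob was given $e$ in copy $j$ also adds $w_{m,e}$. The three bits sum to
\[
x_{m,p}+y_{m,q}+w_{m,e}+\big(w_{m,e}+u_m(e)x_0+x_{m,p}+x_{m,q}+\sigma_{m,e}\big)+(x_{m,q}+y_{m,q})
=f_ig_j+\sigma_{m,e}.
\]
In copy $i$, each player answers with the sum of their bits over all $j\neq i$. The hypothesis of Lemma~\ref{lem:cross} can fail only if two labels coincide or one of the $n(n-1)$ noise bits above is $1$. This has probability at most $\binom{n}{2}/D+n(n-1)/D\leq 2n^2/D$.
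\end{proof}

\subsection{From High Girth to Hard Targets}
Let $\zeta\in U$ be the unit vector at the coordinate $0$. Writing $\card{\gamma}$ for Hamming weight, define
\[
\mathcal{R}_\ell=\left\{M_\ell^{T}\gamma\;:\;\gamma\in\F_2^{\Omega_\ell},\ \card{\gamma}\leq D\right\}\subseteq U.
\]
These are the sums of at most $D$ rows of $M_\ell$. The set $\mathcal{R}_\ell$ does not depend on $u_\ell$.
\begin{lemma}\label{lem:distinct}
The vectors $M_\ell^T\gamma+b\zeta$, for $\card{\gamma}\leq D$ and $b\in\F_2$, are all distinct.
\end{lemma}
\begin{proof}
Suppose $M_\ell^T\gamma+b\zeta=M_\ell^T\gamma'+b'\zeta$, and for $m\neq \ell$ let $E_m$ be the set of edges $e$ with $\gamma_{m,e}\neq\gamma'_{m,e}$. Comparing the coordinates $(m,v)$ shows that every vertex has even degree in $E_m$. If $E_m$ were non-empty it would therefore contain a cycle, which is impossible since $\card{E_m}\leq 2D$. Hence $\gamma=\gamma'$, and then $b=b'$.
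\end{proof}
\begin{definition}
A map $\phi\colon V\to U$ \emph{$\ell$-explains} the edge $e=pq$ if $\phi(p)+\phi(q)+u_\ell(e)\zeta\in\mathcal{R}_\ell$.
\end{definition}
\begin{lemma}\label{lem:count}
There are $u_1,\ldots,u_D$ such that for each $\ell\in[D]$, every map $\phi\colon V\to U$ $\ell$-explains at most $0.55\card{E}$ edges.
\end{lemma}
\begin{proof}
Choose all the values $u_m(e)$ uniformly and independently. Fix $\ell$ and condition on the functions $u_m$ for $m\neq\ell$, which determines $\mathcal{R}_\ell$.

Let $\Phi$ be the set of maps $\phi\colon V\to U$ for which there is a rooted forest on the vertex set $V$ such that $\phi$ vanishes at the roots, and $\phi(v)+\phi(v')\in\mathcal{R}_\ell+\{0,\zeta\}$ whenever $v'$ is the parent of $v$. This set does not depend on $u_\ell$. A member of $\Phi$ is determined by listing, for each vertex, its parent (or that it is a root) and one element of $\mathcal{R}_\ell+\{0,\zeta\}$. Since $\card{\mathcal{R}_\ell}\leq(\card{\Omega_\ell}+1)^D\leq (DNd)^D=\exp(O(D^2\log D))$, we get
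\[
\card{\Phi}\leq\big(2\card{V}\card{\mathcal{R}_\ell}\big)^{\card{V}}\leq\exp\big(O(ND^2\log D)\big).
\]

It suffices to consider maps in $\Phi$. Indeed, given any $\phi$, take a rooted spanning forest of the graph on $V$ formed by the edges that $\phi$ $\ell$-explains, with one tree for each connected component. On each component, add to $\phi$ its value at the root. The resulting map lies in $\Phi$, and it $\ell$-explains every edge that $\phi$ does.

Now fix $\phi\in\Phi$. By Lemma~\ref{lem:distinct}, the sets $\mathcal{R}_\ell$ and $\mathcal{R}_\ell+\zeta$ are disjoint, so each edge $e$ is $\ell$-explained for at most one of the two values of $u_\ell(e)$. By Hoeffding's inequality, more than $0.55\card{E}$ edges are $\ell$-explained with probability at most $\exp(-\card{E}/200)\leq\exp(-ND^3/400)$. A union bound over $\phi$ and $\ell$ bounds the probability of failure by
\[
D\cdot\exp\big(O(ND^2\log D)-ND^3/400\big),
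\]
which is less than $1$ for large $D$.
\end{proof}
From now on $u_1,\ldots,u_D$ are as in Lemma~\ref{lem:count}.

\subsection{From Strategies to Explained Edges}
In this subsection we fix $\ell$ and write $\Omega,M,\mathcal{R}$ for $\Omega_\ell,M_\ell,\mathcal{R}_\ell$. The variables $w,x,y,\sigma$ are distributed as in Definition~\ref{def:game}. For $A\colon\F_2^\Omega\times U\to\{-1,1\}$ and $\alpha\in U$, let
\[
\widehat{A}_w(\alpha)=\Expect{x}{A(w,x)(-1)^{\alpha\cdot x}},
\qquad
\mu_A(\alpha)=\Expect{w}{\widehat{A}_w(\alpha)^2}.
\]
By Parseval's identity, $\mu_A$ is a probability distribution on $U$. It is unchanged if $A$ is multiplied by a $\pm1$-valued function of $w$, and it is translated by $\zeta$ if $A$ is multiplied by $(-1)^{x_0}$.
\begin{lemma}\label{lem:fourier}
For all $A,B\colon\F_2^\Omega\times U\to\{-1,1\}$ and $C\colon U\times\F_2^\Omega\to\{-1,1\}$,
\[
\Expect{w,x,y,\sigma}{A(w,x)B(w,y)C(x+y,w+Mx+\sigma)}^2\leq\Prob{\alpha\sim\mu_A,\ \beta\sim\mu_B}{\alpha+\beta\in\mathcal{R}}+\exp(-4),
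\]
where $\alpha$ and $\beta$ are independent.
\end{lemma}
\begin{proof}
Put $z=x+y$ and $t=w+Mx$, so that $x,z,t$ are independent and uniform. Define $C_z=C(z,\cdot)$ and
\[
F_z(t)=\Expect{x}{A(t+Mx,x)B(t+Mx,x+z)}.
\]
With $\rho=1-2/D$, the expectation in the statement equals
\[
\Expect{z,t,\sigma}{F_z(t)C_z(t+\sigma)}=\Expect{z}{\sum_{\gamma\in\F_2^\Omega}\rho^{\card{\gamma}}\widehat{F_z}(\gamma)\widehat{C_z}(\gamma)}.
\]
We apply Cauchy--Schwarz, and use $\sum_\gamma\widehat{C_z}(\gamma)^2=1$ and $\sum_\gamma\widehat{F_z}(\gamma)^2\leq 1$. The square of this expectation is then at most
\begin{equation}\label{eq:lowdeg}
\sum_{\gamma}\rho^{2\card{\gamma}}\Expect{z}{\widehat{F_z}(\gamma)^2}\leq\sum_{\card{\gamma}\leq D}\Expect{z}{\widehat{F_z}(\gamma)^2}+\rho^{2D},
\end{equation}
and $\rho^{2D}\leq\exp(-4)$. Returning to the variable $w$ and expanding $B(w,\cdot)$ in characters gives
\begin{align*}
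\widehat{F_z}(\gamma)
&=\Expect{w,x}{A(w,x)B(w,x+z)(-1)^{\gamma\cdot w+(M^T\gamma)\cdot x}}\\
&=\sum_{\beta\in U}(-1)^{\beta\cdot z}\,\Expect{w}{(-1)^{\gamma\cdot w}\widehat{A}_w(\beta+M^T\gamma)\widehat{B}_w(\beta)}.
\end{align*}
By Parseval's identity in $z$, followed by Cauchy--Schwarz in $w$,
\[
\Expect{z}{\widehat{F_z}(\gamma)^2}\leq\sum_{\beta\in U}\mu_A(\beta+M^T\gamma)\mu_B(\beta)=\Prob{\alpha\sim\mu_A,\ \beta\sim\mu_B}{\alpha+\beta=M^T\gamma}.
\]
By Lemma~\ref{lem:distinct}, these events are disjoint for distinct $\gamma$ of weight at most $D$. Their union is the event $\alpha+\beta\in\mathcal{R}$, so the lemma follows from~\eqref{eq:lowdeg}.
\end{proof}

Consider now a deterministic strategy for the label $\ell$, with answers written as signs. It consists of functions $A_p(w,x)$ and $A_e(w,x)$ for Alice, $B_q(w,y)$ and $B_e(w,y)$ for Bob, and $C_e(z,h)$ for Charlie. Let $\eps_e$ be the probability of losing given the edge $e$. Define a random map $\phi\colon V\to U$ by sampling $\phi(p)\sim\mu_{A_p}$ for $p\in P$ and $\phi(q)\sim\mu_{B_q}$ for $q\in Q$, all independently.
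\begin{lemma}\label{lem:decode}
For every $e\in E$, we have $1-6\eps_e\leq\sqrt{\Prob{\phi}{\phi\text{ $\ell$-explains }e}+\exp(-4)}$.
\end{lemma}
\begin{proof}
Write $e=pq$ and $\chi(x)=(-1)^{x_0u_\ell(e)}$, and set
\begin{align*}
T_1(w,x,y,\sigma)&=\chi(x)A_p(w,x)B_e(w,y)C_e(x+y,w+Mx+\sigma),\\
T_2(w,x,y,\sigma)&=\chi(x)A_e(w,x)B_q(w,y)C_e(x+y,w+Mx+\sigma).
\end{align*}
The players win on heads if $T_1=1$, and on tails if $T_2=1$. Thus, with $\delta_i=\Pr[T_i=-1]$, we have $\delta_1+\delta_2=2\eps_e$. Note that
\[
(T_1T_2)(w,x,y,\sigma)=A_p(w,x)A_e(w,x)B_e(w,y)B_q(w,y).
\]
Let $x',y',\sigma'$ be independent copies of $x,y,\sigma$, and consider the two products
\[
T_1(w,x,y,\sigma)\cdot(T_1T_2)(w,x',y,\sigma')
\qquad\text{and}\qquad
T_2(w,x,y,\sigma)\cdot(T_1T_2)(w,x,y',\sigma').
\]
They equal $-1$ with probability at most $2\delta_1+\delta_2$ and $\delta_1+2\delta_2$ respectively, and the smaller of these bounds is at most $3\eps_e$. Both products have the form
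\begin{equation}\label{eq:merged}
\psi(w)\chi(x)A_p(w,x)B_q(w,y)C_e(x+y,w+Mx+\sigma),
\end{equation}
with $\psi(w)=A_p(w,x')A_e(w,x')$ in the first and $\psi(w)=B_e(w,y')B_q(w,y')$ in the second. Fixing $x'$ or $y'$ suitably, we obtain $\psi\colon\F_2^\Omega\to\{-1,1\}$ for which~\eqref{eq:merged} has expectation at least $1-6\eps_e$.

Apply Lemma~\ref{lem:fourier} to $A(w,x)=\psi(w)\chi(x)A_p(w,x)$, $B=B_q$ and $C=C_e$. The distribution $\mu_A$ is that of $\phi(p)+u_\ell(e)\zeta$, and $\mu_B$ is that of $\phi(q)$. Hence the probability in Lemma~\ref{lem:fourier} is exactly the probability that $\phi$ $\ell$-explains $e$.
\end{proof}

\subsection{Concluding Theorem~\ref{thm:three} and Corollary~\ref{cor:main}}
\begin{proof}[Proof of Theorem~\ref{thm:three}]
The bound on the repeated game is Lemma~\ref{lem:repeated}. For a single copy, fix a label and a strategy, and let $\eps=\Expect{e}{\eps_e}$ be the probability of losing. By Lemma~\ref{lem:count}, every outcome of $\phi$ explains at most a $0.55$ fraction of the edges. Averaging Lemma~\ref{lem:decode} over $e$ and using concavity of the square root gives
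\[
1-6\eps\leq\sqrt{0.55+\exp(-4)}<0.76.
\]
Thus $\eps>0.04$ for every label, and $\val(G_D)\leq 0.96$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For the first item, add to $G_D$ another $k-3$ players who always receive the same question. Their answers are constants, so the values in Theorem~\ref{thm:three} are unaffected. Let $G$ be the game that plays this one with probability $1-1/D$, and otherwise draws each player's question uniformly and independently. The target is extended by $0$ outside the original support. Then $\val(G)\leq 0.96+1/D$, and for $b=\lfloor\sqrt{D}/4\rfloor$ we have $\val(G^{\otimes b})\geq\frac12-\frac1{16}-\frac bD\geq\frac14$. Playing blocks of at most $b$ copies independently gives $\val(G^{\otimes n})\geq 4^{-\lceil n/b\rceil}\geq\frac14\cdot2^{-2n/b}$, which suffices when $D$ is large.

For the second item, pass to a subsequence of $D$ along which $\val(G_D^{\otimes t})$ converges for every $t$, say to $v_t$. The sequence $v_t$ is non-increasing and lies in $[1/2,0.96]$, so there is $s$ with $v_s-v_t\leq\gamma/2$ for all $t\geq s$. Given $n$, take $G=G_D^{\otimes s}$ for a sufficiently large $D$ in the subsequence.
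\end{proof}

\section{Proof of Theorem~\ref{thm:four}}
Let $r\geq5$ be prime, let $K=\F_{2^r}$, and let $\Tr\colon K\to\F_2$ be the trace, $\Tr(\alpha)=\sum_{s=0}^{r-1}\alpha^{2^s}$. Since $r$ is odd, $\Tr(1)=1$.
\begin{definition}
In the game $H_r$, the verifier picks $\lambda\in K\setminus\F_2$ and $\alpha,\beta\in K$ uniformly and independently. All four players get $\lambda$, and in addition they get, respectively,
\[
L_1(\alpha,\beta)=\alpha,\qquad L_2(\alpha,\beta)=\beta,\qquad L_3(\alpha,\beta)=\alpha+\beta,\qquad L_4(\alpha,\beta)=\alpha+\lambda\beta.
\]
Each player answers with one bit, and they win if the answers sum to $\Tr(\alpha)\Tr(\beta)$.
\end{definition}

\subsection{From Non-conjugate Labels to Winning All Copies}
\begin{lemma}\label{lem:repeated4}
For all $n$, we have $\val(H_r^{\otimes n})\geq\frac12-\frac{rn^2}{2^r}$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:cross} with $f=\Tr(\alpha)$ and $g=\Tr(\beta)$. Each label has at most $r$ Galois conjugates. So, except with probability $\binom n2\frac{r}{2^r-2}\leq rn^2/2^r$, no two of the $n$ labels are conjugate. It suffices to show that in this case the players can share $\Tr(\alpha)\Tr(\beta')$ for any two distinct copies $(\lambda,\alpha,\beta)$ and $(\lambda',\alpha',\beta')$.

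For $0\leq s,t<r$, let $\mu,a,b$ be the $2^s$-th powers of $\lambda,\alpha,\beta$, and let $\nu,a',b'$ be the $2^t$-th powers of $\lambda',\alpha',\beta'$. In characteristic $2$ we have
\[
(1+\mu)aa'+\mu(1+\nu)bb'+\mu(a+b)(a'+b')+(a+\mu b)(a'+\nu b')=(\mu+\nu)\,ab'.
\]
Squaring is additive, so the $j$th player can compute the $j$th term on the left. Also, $\mu+\nu$ is known to everyone and is non-zero, as the labels are not conjugate. Dividing by it and summing over $s$ and $t$, the players obtain four elements of $K$ whose sum is
\[
\sum_{s,t}\alpha^{2^s}(\beta')^{2^t}=\Tr(\alpha)\Tr(\beta').
\]
Each player now applies $\Tr$, which is additive and is the identity on $\F_2$.
\end{proof}

\subsection{From Strategies to Quadratic Polynomials}
We view $K$ as $\F_2^r$, and call a function \emph{quadratic} if it is a polynomial over $\F_2$ of degree at most $2$. We use the degree $2$ case of the Reed--Muller test of Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman.
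\begin{thm}[Theorem 1 in~\cite{BKSSZ}]\label{thm:rm}
There is an absolute constant $\eps_1>0$ such that the following holds. If $f\colon\F_2^r\to\F_2$ is at relative distance $\delta$ from the set of quadratic functions, then the sum of $f$ over a uniformly random $3$-dimensional affine subspace is non-zero with probability at least $\min(4\delta,\eps_1)$.
\end{thm}
\begin{lemma}\label{lem:quadratic}
Fix $\lambda\in K\setminus\F_2$, and suppose that $f_1,\ldots,f_4\colon K\to\F_2$ lose with probability $\eps<\min(\eps_1/16,1/68)$ given $\lambda$. Then there are quadratic $P_1,\ldots,P_4\colon K\to\F_2$ such that
\begin{equation}\label{eq:exact}
P_1(\alpha)+P_2(\beta)+P_3(\alpha+\beta)+P_4(\alpha+\lambda\beta)=\Tr(\alpha)\Tr(\beta)\qquad\text{for all }\alpha,\beta\in K.
\end{equation}
\end{lemma}
\begin{proof}
The function $R(\alpha,\beta)=\Tr(\alpha)\Tr(\beta)+\sum_if_i(L_i(\alpha,\beta))$ is non-zero on an $\eps$ fraction of $K^2$. Fix $j$. Choose a uniform $v\in K^2$ and, independently, a uniform $h_i\in\ker L_i$ for each $i\neq j$. Sum $R$ over the eight points $v+\sum_{i\in I}h_i$, where $I\subseteq[4]\setminus\{j\}$. Each of these points is uniform, so the sum is non-zero with probability at most $8\eps$.

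The target contributes $0$ to this sum because it is quadratic, and for $i\neq j$ the terms involving $f_i$ cancel in pairs. What remains is the third derivative of $f_j$ at $L_j(v)$ in the three directions $L_j(h_i)$. Since $\lambda\notin\{0,1\}$, the map $L_j$ is a bijection from $\ker L_i$ to $K$, so these directions are uniform and independent. They are linearly independent over $\F_2$ with probability at least $1/2$. Hence the test in Theorem~\ref{thm:rm} rejects $f_j$ with probability at most $16\eps<\eps_1$, and $f_j$ is within distance $4\eps$ of a quadratic $P_j$.

It follows that~\eqref{eq:exact} fails on at most a $17\eps<1/4$ fraction of $K^2$. A non-zero quadratic function is non-zero on at least a quarter of its domain, so~\eqref{eq:exact} holds everywhere.
\end{proof}

\subsection{Concluding Theorem~\ref{thm:four}}
By Lemmas~\ref{lem:repeated4} and~\ref{lem:quadratic}, the theorem holds with $\eps=\min(\eps_1/16,1/68)$ once we show that~\eqref{eq:exact} has no quadratic solution. Suppose it has one, and let $b_j(s,t)=P_j(s+t)+P_j(s)+P_j(t)+P_j(0)$. Each $b_j$ is a symmetric $\F_2$-bilinear form with $b_j(s,s)=0$. Adding~\eqref{eq:exact} at the points $(\alpha,\beta)$, $(\alpha,0)$, $(0,\beta)$ and $(0,0)$ gives
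\begin{equation}\label{eq:bilinear}
b_3(\alpha,\beta)+b_4(\alpha,\lambda\beta)=\Tr(\alpha)\Tr(\beta).
\end{equation}
Let $\theta_1,\ldots,\theta_r$ be a basis of $K$ over $\F_2$, and let $\theta_1^*,\ldots,\theta_r^*$ be its dual basis with respect to the trace. We sum~\eqref{eq:bilinear} over the pairs $(\alpha,\beta)=(\theta_i,\theta_i^*)$.

For any $c\in K$ we have $c\theta_i^*=\sum_{k}\Tr(c\theta_i^*\theta_k^*)\theta_k$, and therefore
\[
\sum_ib_j(\theta_i,c\theta_i^*)=\sum_{i,k}\Tr(c\theta_i^*\theta_k^*)\,b_j(\theta_i,\theta_k)=0,
\]
because the diagonal terms vanish and the terms $(i,k)$ and $(k,i)$ cancel. Taking $c=1$ and $c=\lambda$, we see that the left side of~\eqref{eq:bilinear} sums to $0$. On the other hand $\sum_i\Tr(\theta_i)\theta_i^*=1$, so the right side sums to $\Tr(1)=1$. This contradiction completes the proof.\qed

\end{document}
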